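# Maximal averages over degenerate hypersurfaces: the spherical range and the Gauss map

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and statement of results

Throughout, $Q$ is a smooth hypersurface in $\mathbf R^d$, $d=n+1\ge 4$, with surface measure $d\sigma$, and $\phi$ is a smooth compactly supported function on $Q$. We study the operator

$$Mf(x)=\sup_{t>0}\Big|\int_Q f(x-tq)\,\phi(q)\,d\sigma(q)\Big| \tag{1.1}$$

Call $q_0\in Q$ *transversal* if the affine tangent plane at $q_0$ misses the origin. If $\phi$ is nonzero at a transversal point, the function $|x|^{-n}/\log(1/|x|)$, cut off near $0$, shows that $M$ is unbounded on $L^p$ for $p\le \frac d{d-1}$. We say that $M$ has the *spherical range* if it is bounded on $L^p$ for every $p>\frac d{d-1}$. This paper asks which hypersurfaces have this best possible range.

Stein [St1] showed that spheres do, and Greenleaf [Gr] extended this to hypersurfaces of nonvanishing Gaussian curvature. With only $k\ge2$ nonvanishing principal curvatures, [Gr] gives $p>\frac{k+1}k$, which is sharp for cylinders. More generally, Fourier decay of order $\rho>\frac12$ gives $p>1+\frac1{2\rho}$ by [R]. These results reach the spherical range only when the decay is that of a sphere.

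Vanishing curvature has often been handled by the damping method of Sogge and Stein [SoSt]. In $\mathbf R^3$, the case $p>2$ at transversal points was settled by Ikromov, Kempe and Müller [IkKeMu], and Greenblatt [G] reproved much of their theorem by damping. The case $p\le 2$ in $\mathbf R^3$ is studied in [BuDIkMu] and [BuIkMu]. In all dimensions, Oh [Oh] proved that finite type gives boundedness for some finite $p$, and that decay of order $\frac12$ gives $p>2$. For $d\ge4$ and $p<2$, the sharp results known to us concern special classes, mostly convex or mixed homogeneous; see [NaSeWa] and [IoSaSe].

We will show that in high dimensions the spherical range requires far less than nonvanishing curvature. What matters is how much of $Q$ can have its normal in a small convex set. No convexity, analyticity or homogeneity will be assumed.

**The Gauss exponent.**

Let $\nu(q)$ be a unit normal at $q$, and let $|T|$ denote Lebesgue measure.

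**Definition 1.1.** The *Gauss exponent* $\alpha(q_0)$ is the supremum of the $a\ge0$ for which there are a neighborhood $Q'$ of $q_0$ and a constant $C$ such that, for all symmetric convex bodies $T\subset\mathbf R^d$,

$$\sigma\{q\in Q':\nu(q)\in T\}\le C|T|^a \tag{1.2}$$

After a rotation, $Q$ is the graph of a function $g$ near $q_0=(y_0,g(y_0))$. Condition (1.2) is then equivalent to the following: on some neighborhood $V$ of $y_0$, for all convex bodies $T\subset \mathbf R^n$,

$$|\{y\in V:\nabla g(y)\in T\}|\le C|T|^a \tag{1.3}$$

To pass between the two forms, slice a body in $\mathbf R^d$ at height $-1$, or take the convex hull of $\pm(T\times\{-1\})$.

One always has $\alpha(q_0)\le1$, with equality where the Gaussian curvature is nonzero. Inequalities like (1.3) were introduced by Oberlin [Ob]; see also [Gre]. Here the inequality is imposed on the Gauss image of $Q$ rather than on $Q$ itself.

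Our main theorem says that the threshold for the spherical range occurs when $\alpha$ has size $1/d$.

**Theorem 1.1.**

**a)** *If $\alpha(q)\ge\frac4d$ at every $q$ in the support of $\phi$, then $M$ is bounded on $L^p$ for all $p>\frac d{d-1}$.*

**b)** *If $M$ is bounded on $L^p$ for all $p>\frac d{d-1}$, then $\alpha(q_0)\ge\frac1{d-1}$ at every transversal point $q_0$ with $\phi(q_0)\ne0$.*

The hypothesis of a) can be verified without locating the zeros of the curvature. A real form $P$ is called *nonsingular* if $\nabla P$ has no complex zero except $0$. It need not be definite.

**Theorem 1.2.** *Let $2\le m\le\frac d4+1$. Suppose $Q$ is either the set $\{P=1\}$ for a nonsingular form $P$ of degree $m$, or the graph of a polynomial of degree $m$ with nonsingular leading form. If $\phi\not\equiv0$, then $M$ is bounded on $L^p$ if and only if $p>\frac d{d-1}$.*

*For $m>d$, the conclusion fails for $P=x_1^m+\dots+x_d^m$ whenever $\phi(0,\dots,0,1)\neq 0$.*

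Thus Stein's theorem holds for every nonsingular form once the number of variables exceeds a linear function of the degree, and linearly many variables are needed. For comparison, Fourier decay gives only $p>1+\frac m{2(d-1)}$ even for the diagonal form; see [H].

Theorem 1.1 also determines, up to a constant factor, the least number of nonvanishing principal curvatures compatible with the spherical range.

**Theorem 1.3.** *For all large $d$ there is a transversal hypersurface in $\mathbf R^d$, with at most $8\lceil\log_2d\rceil$ nonzero principal curvatures at each point, for which $M$ has the spherical range.*

*If $Q$ is transversal, has at most $\log_8(n/2)$ nonzero principal curvatures at each point, and $\phi\not\equiv0$, then $M$ does not have the spherical range.*

Theorem 1.1 falls short of an exact characterization, since the two constants differ by a factor of almost $4$. We also do not know whether Theorem 1.2 holds for $\frac d4+1<m\le d$.

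The converse of b) is false. Take $g(y)=1+(|y|^2-1)^2$ near a point with $|y|=1$. The image of Lebesgue measure under $\nabla g$ has density at most $C|\xi|^{1-n}$, so (1.3) holds with $a=\frac1{d-1}$. But a horizontal slab of width $\delta$ contains a part of $Q$ of measure $c\delta^{1/2}$, so $M$ is unbounded for $p<2$.

**Strategy of the Proof.**

We use no damping. Instead we bound the frequency-localized pieces of $M$ from $L^p$ to $L^2$, as in the Fefferman–Stein derivation of Bochner–Riesz estimates from $L^2$ restriction [F]. The substitute for the restriction theorem is the following estimate for arbitrary smooth phases. In it, $n$ and $k$ are any positive integers.

**Theorem 1.4.** *Let $U\subset\mathbf R^n$ and $V\subset\mathbf R^k$ be bounded open sets, let $\Phi$ be real and smooth on $U\times V$, and let $b\in C_c^\infty(U\times V)$. Suppose that $0<a\le1$ and that, for all $x\in U$ and all convex $T\subset\mathbf R^n$,*

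$$|\{y\in V:\nabla_x\Phi(x,y)\in T\}|\le C_0|T|^a \tag{1.4}$$

*Then for $\lambda\ge1$ and $\epsilon>0$,*

$$\Big\|\int e^{i\lambda\Phi(\cdot,y)}b(\cdot,y)\,dy\Big\|_{2/a}\le C\lambda^{-\frac{na}2+\epsilon} \tag{1.5}$$

$$\Big\|\int e^{i\lambda\Phi(\cdot,y)}b(\cdot,y)f(y)\,dy\Big\|_{4/a}\le C\lambda^{-\frac{na}4+\epsilon}\|f\|_2 \tag{1.6}$$

*For fixed $a$, $C_0$ and $\epsilon$, the constants are uniform over bounded subsets of $C^\infty$ and $C_c^\infty$.*

The exponent $2/a$ in (1.5) is sharp in general. Bourgain's phase [B], namely $x_1y_1+x_2y_2+(y_2+x_3y_1)^2$, satisfies (1.4) with $a=\frac12$. Its integral has size $\lambda^{-1/2}$ within $c/\lambda$ of the surface $x_1=x_2x_3$, so the $L^s$ bound $\lambda^{-3/s+\epsilon}$ fails for $s<4$.

When $\Phi$ is linear in $x$, (1.6) is a Fourier extension estimate for an arbitrary submanifold. Its exponent is within a factor of $2$ of the one forced by Knapp's example, in every dimension and codimension.

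The proof of Theorem 1.4 starts from the idea of Basu, Guo, Zhang and Zorin-Kranich [BaGuZhZo] of controlling an oscillatory integral by a function definable in an o-minimal structure. Their function is nonnegative, whereas ours has many vanishing moments, which lets it detect decay faster than $\lambda^{-1}$.

The main new step is Lemma 2.2: the unit neighborhood of a definable set of volume $v$ contains an ellipsoid of volume nearly $v^{1/2}$. A large superlevel set therefore contains a large ellipsoid, and testing against that ellipsoid contradicts (1.4).

Section 2 contains the geometric lemmas, section 3 proves Theorem 1.4, and section 4 proves Theorems 1.1–1.3.

## 2. Lemmas about polynomial maps and convex sets

We write $B$ for the closed unit ball. The constants $c$ and $C$ may change from line to line.

**Lemma 2.1.** *Let $\chi:\mathbf R^N\to\mathbf R^N$ be a polynomial map of degree at most $D$. Put $\Delta=\sup|\det\chi'|$ and $R=1+\sup\|\chi'\|$, with suprema over $[0,1]^N$, and assume $\Delta>0$. Then $\chi([0,1]^N)+\frac12B$ contains an ellipsoid of volume at least $c\Delta^{1/2}$ and diameter at most $CR^{1/2}$. The constants depend only on $N$ and $D$.*

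**Proof.** Write $L(s)=\chi'(s)$, and let $\ell_1\ge\dots\ge\ell_N$ be its singular values. The matrix $\wedge^kL$ of $k\times k$ minors has polynomial entries and has norm $\ell_1\cdots\ell_k$.

Choose $s_0\in[\frac14,\frac34]^N$ maximizing the product over $k$ of the squared Hilbert–Schmidt norms of $\wedge^kL$. For polynomials of bounded degree, the supremum of a product on this cube is comparable to the product of the suprema on $[0,1]^N$. Hence

$$\|\wedge^kL(s_0)\|\ge c\sup_{[0,1]^N}\|\wedge^kL\|,\qquad 1\le k\le N \tag{2.1}$$

We first arrange that no singular value is small. Let $O$ be the orthogonal factor in the polar decomposition of $L(s_0)$, and let $\tau=\frac1{2\sqrt N}$. Replace $\chi$ by $\chi+\tau O(s-s_0)$. This moves each image point by at most $\frac12$ and increases each singular value at $s_0$ by $\tau$. It preserves (2.1), because

$$\sup\|\wedge^k(L+\tau O)\|\le C\sum_{j=0}^k\sup\|\wedge^jL\|\le C\prod_{j\le k}(\ell_j(s_0)+\tau)$$

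So it suffices to find the ellipsoid in the image of the new map, for which we keep the same notation.

The derivatives of the polynomial $\wedge^kL$ are bounded by $C\sup\|\wedge^kL\|$. Thus there is a ball $B_0\subset[0,1]^N$ of radius $c$ about $s_0$ on which

$$\ell_N\ge c,\qquad\|\nabla\wedge^kL\|\le C\ell_1\cdots\ell_k \tag{2.2}$$

Fix $s\in B_0$ and orthonormal bases with $L(s)u_j=\ell_je_j$. Put $c_{ij}^l=\langle\partial_{u_i}\partial_{u_j}\chi(s),e_l\rangle$ and $k=\min(j,l)$. Consider the minor of $L$ with rows $1,\dots,k-1,l$ and columns $1,\dots,k-1,j$. Its derivative in the direction $u_i$ is

$$\ell_1\cdots\ell_{k-1}\,c_{ij}^l\quad\text{if } j\ne l,\qquad\qquad \ell_1\cdots\ell_k\sum_{h\le k}\frac{c_{ih}^h}{\ell_h}\quad\text{if } j=l$$

So (2.2) gives $|c_{ij}^l|\le C\max(\ell_j,\ell_l)$; in the second case one subtracts the sums for $k$ and $k-1$. Since $c_{ij}^l$ is symmetric in $i$ and $j$, it follows that

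$$|c_{ij}^l|\le C\big(\ell_l+\min(\ell_i,\ell_j)\big)\le C\big(\ell_l+\sqrt{\ell_i\ell_j}\,\big) \tag{2.3}$$

Let $S=(LL^T)^{1/2}$. Given $v\in\mathbf R^N$, solve $\dot s=L(s)^{-1}v$ with $s(0)=s_0$. Then $\chi(s(t))=\chi(s_0)+tv$ as long as $s(t)\in B_0$. Put

$$G(t)=\langle S(s(t))^{-1}v,v\rangle^{1/2}$$

Write $v=\sum v_ie_i$ in the basis attached to $s(t)$. Then $|v_i|\le G\sqrt{\ell_i}$, and so $|\dot s|\le CG$.

In these bases, $\dot L_{lj}=\sum_ic_{ij}^lv_i/\ell_i$. Differentiating $S^2=LL^T$ gives

$$\dot S_{lj}=\frac{\ell_j\dot L_{lj}+\ell_l\dot L_{jl}}{\ell_l+\ell_j}$$

Therefore

$$\frac d{dt}G^2=-\langle\dot SS^{-1}v,S^{-1}v\rangle=-2\sum_{i,j,l}\frac{v_iv_jv_l\,c_{ij}^l}{\ell_i\ell_l(\ell_l+\ell_j)} \tag{2.4}$$

By (2.3), each term is at most $CG^3$ times

$$\frac{\sqrt{\ell_j\ell_l}}{\sqrt{\ell_i}\,(\ell_l+\ell_j)}+\frac{\ell_j}{\sqrt{\ell_l}\,(\ell_l+\ell_j)}\le\ell_i^{-1/2}+\ell_l^{-1/2}\le C$$

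Hence $|\frac d{dt}G^2|\le CG^3$. If $G(0)\le c_1$ for a small enough $c_1$, then $G\le2c_1$ and $s(t)\in B_0$ for $0\le t\le1$.

So the image of $\chi$ contains $\chi(s_0)+c_1S(s_0)^{1/2}B$. This ellipsoid has semiaxes $c_1\sqrt{\ell_j(s_0)}$. They are at most $CR^{1/2}$, and their product is at least $c\Delta^{1/2}$ by (2.1). ∎

Below, *definable* means definable in the o-minimal structure $\mathbf R_{\rm an,exp}$ of [DMM]. Semialgebraic sets and functions are definable, and definability is preserved by Boolean operations, quantifiers and differentiation. A *definable family* is the collection of fibers of one definable set. We use three known facts.

**(D1)** If $h(z,y)$ is semialgebraic and integrable in $y$ for each $z$, then $\int h(z,y)\,dy$ is a definable function of $z$ ([ClMi], Theorem 1.3).

**(D2)** The members of a definable family of functions on $\mathbf R$ are piecewise monotone, with a uniformly bounded number of pieces ([D], Chapter 3).

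**(D3)** Given a definable family of subsets of $(0,1)^N$ and an integer $r$, each member of dimension $N$ is the union of the images of a uniformly bounded number of maps on $(0,1)^N$ of $C^r$ norm at most $1$. This is the Yomdin–Gromov parametrization, in the form given in [PW], section 5.

**Lemma 2.2.** *Fix a definable family of subsets of $\mathbf R^N$ and a number $\eta>0$. Let $R$ be sufficiently large, and let $Z\subset RB$ be a member of positive measure. Then $Z+B$ contains an ellipsoid of volume at least $cR^{-N\eta/2}|Z|^{1/2}$ and diameter at most $CR^{1/2}$. The constants do not depend on $Z$ or $R$.*

**Proof.** Choose $r$ with $r\eta\ge2$. Rescale and apply (D3), treating $R$ as one more parameter. This writes $Z$ as a union of boundedly many images of maps of $C^r$ norm at most $CR$. One of these maps has Jacobian at least $c|Z|$ in absolute value at some point $s^*$.

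Take a closed cube of side $R^{-\eta}$ in $(0,1)^N$ containing $s^*$. On this cube, the map differs from its Taylor polynomial of degree $r-1$ at $s^*$ by at most $CR^{1-r\eta}\le\frac12$. Rescale the cube to $[0,1]^N$ and apply Lemma 2.1 to the polynomial, for which $\Delta\ge cR^{-N\eta}|Z|$. ∎

The next two lemmas are needed only for Theorems 1.2 and 1.3. They use a form of the determinant method of [BoP], with bases built from products of the given polynomials as in [CoZ].

**Lemma 2.3.** *Let $\Gamma$ be a finite set of multiindices in $k$ variables, and put $s(\Gamma)=\max_i\sum_{\beta\in\Gamma}\beta_i$. Let $\{R_j\}$ be a basis of the span of $\{y^\beta:\beta\in\Gamma\}$ whose coefficient matrix has determinant $\Delta$. For $\eta>0$ and measurable $E\subset[-K,K]^k$,*

$$|\Delta|\,|E|^{(1+\eta)s(\Gamma)}\le C_{\Gamma,K,\eta}\prod_j\sup_E|R_j| \tag{2.5}$$

**Proof.** Assume $|E|>0$ and let $\vartheta=\frac1{1+\eta}$. Order monomials by the exponent of $y_k$, then by that of $y_{k-1}$, and so on.

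We claim there are $\ell_i\in(0,2K]$ with $(\ell_1\cdots\ell_k)^\vartheta\ge c|E|$ such that every polynomial $R$ with leading term $y^\beta$ satisfies

$$\sup_E|R|\ge c_\beta\,\ell^\beta \tag{2.6}$$

For $k=1$, take $\ell_1=|E|$ and evaluate at a point of $E$ whose distance from every root is at least $c_\beta|E|$.

For $k>1$, let $E'(\ell)$ be the set of $y'\in\mathbf R^{k-1}$ over which the fiber of $E$ has measure at least $\ell$. Since $|E|=\int_0^{2K}|E'(\ell)|\,d\ell$ and $\vartheta<1$, some $\ell_k$ satisfies $\ell_k^\vartheta|E'(\ell_k)|\ge c|E|$. Choose $\ell_1,\dots,\ell_{k-1}$ for $E'(\ell_k)$ by induction. To get (2.6), apply the induction hypothesis to the coefficient of $y_k^{\beta_k}$ in $R$, and then the case $k=1$ in the fiber. This proves the claim.

Let $\mathcal K$ be the set of $R$ in the span with $\sup_E|R|\le1$. By (2.6), if two members of $\mathcal K$ have the same coefficients above $y^\beta$, their coefficients of $y^\beta$ differ by at most $C\ell^{-\beta}$. Fubini's theorem gives

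$$|\mathcal K|\le C\prod_{\beta\in\Gamma}\ell^{-\beta}\le C(\ell_1\cdots\ell_k)^{-s(\Gamma)}\le C|E|^{-(1+\eta)s(\Gamma)}$$

On the other hand, $\mathcal K$ contains the convex hull of the polynomials $\pm R_j/\sup_E|R_j|$, whose volume is $c|\Delta|/\prod_j\sup_E|R_j|$. ∎

**Lemma 2.4.** *Let $f=(f_1,\dots,f_k)$ be real polynomials of degree $e\ge1$ on $\mathbf R^k$ whose leading forms have no common complex zero except $0$. For $0<a<\frac1e$ and all convex bodies $T\subset\mathbf R^k$,*

$$|\{y\in[-K,K]^k:f(y)\in T\}|\le C_{f,K,a}|T|^a \tag{2.7}$$

**Proof.** Call the set on the left $E$. By John's theorem we may assume that $T$ is a rectangular box with center $\xi$, sides $\epsilon_i$, and volume at most $1$. For a suitable rotation $O$, the components of $\tilde f=O(f-\xi)$ satisfy $|\tilde f_i|\le\epsilon_i$ on $E$.

The leading forms are a homogeneous system of parameters. Hence $\mathbf R[y]$ is a free module over the ring they generate, with a finite homogeneous basis $\{h_j\}$ ([E], Chapter 18).

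For large $N$, put $N_j=\lfloor(N-\deg h_j)/e\rfloor$. Comparing leading forms shows that the products $f^\beta h_j$ with $|\beta|\le N_j$ form a basis of the polynomials of degree at most $N$. Denote the dimension of this space by

$$D=\binom{N+k}k=\sum_j\binom{N_j+k}k$$

A rigid motion acts with determinant $\pm1$ on the polynomials of degree at most $N_j$. So the products $\tilde f^\beta h_j$ also form a basis, and the absolute value of its determinant is independent of $T$.

Apply Lemma 2.3 to this basis, with $\Gamma=\{|\beta|\le N\}$ and $s(\Gamma)=\frac{ND}{k+1}$. On the right of (2.5), each $\epsilon_i$ appears with the same exponent

$$\sum_j\frac{N_j}{k+1}\binom{N_j+k}k\ge\Big(\frac Ne-C_f\Big)\frac D{k+1}$$

Thus $|E|^{1+\eta}\le C|T|^{\frac1e-\frac{C_f}N}$. Taking $N$ large and $\eta$ small proves (2.7). ∎

## 3. Oscillatory integral estimates

This section proves Theorem 1.4. We begin with (1.5). Fix a small $\eta>0$; constants may depend on it. We may assume that $b$ is real and $\lambda$ is large. Put $N=n+1$.

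**Reduction to polynomials.**

Cover the support of $b$ by $O(\lambda^{(n+k)\eta})$ nonoverlapping products $X\times Y$ of cubes of side $\lambda^{-\eta}$, and fix one of them. Let $X^*$ be the concentric double of $X$. Then $X^*\times Y\subset U\times V$.

Replace $\Phi$ and $b$ by Taylor polynomials $\Psi$ and $b_0$. With a degree depending only on $n$ and $\eta$, the $C^1$ errors on $X^*\times Y$ are at most $\lambda^{-n-1}$. This changes the integral by $O(\lambda^{-n})$. The coefficients of $\Psi$ and $b_0$ are bounded.

For $\theta\in\lambda X^*$, put

$$J(\theta)=\int_Ye^{i\lambda\Psi(\theta/\lambda,y)}\,b_0(\theta/\lambda,y)\,dy$$

We will show that for $\gamma\ge\lambda^{-n}$,

$$|\{\theta\in\lambda X:|J(\theta)|>\gamma\}|\le C\lambda^{7N\eta}\gamma^{-2/a} \tag{3.1}$$

Since $J$ is bounded and $|\lambda X|\le\lambda^n$, this implies

$$\int_{\lambda X}|J|^{2/a}\,d\theta\le C\lambda^{7N\eta}\log\lambda$$

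Returning to $x=\theta/\lambda$, summing over the cubes and taking $\eta$ small then gives (1.5).

**A definable substitute for $J$.**

Choose an integer $r$ with $r\eta\ge n+1$, and let $\kappa(t)=(1-t^2)_+^{2r+1}$. Define

$$F(\theta,t)=\int_Y\kappa^{(r)}\big(t-\lambda\Psi(\theta/\lambda,y)\big)\,b_0(\theta/\lambda,y)\,dy \tag{3.2}$$

By (D1), these functions form a definable family. Its parameters are $\lambda$, the cubes, and the coefficients of $\Psi$ and $b_0$.

On $\lambda X^*\times\mathbf R$, the function $F$ vanishes unless $|t|\le C\lambda$. For $|\omega|\le r$ we have

$$\partial^\omega F(\theta,t)=\sum_{j=r}^{2r}\int_Y\kappa^{(j)}\big(t-\lambda\Psi(\theta/\lambda,y)\big)\,b_{\omega,j}(\theta/\lambda,y)\,dy \tag{3.3}$$

where the $b_{\omega,j}$ are polynomials of bounded degree with bounded coefficients. In particular, these derivatives are bounded.

Since $\int\kappa(t)e^{it}\,dt>0$, the integral $\int F(\theta,t)e^{it}\,dt$ is a fixed nonzero multiple of $J(\theta)$. Integrating by parts and using (D2) gives

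$$|J(\theta)|\le C\int|\partial_tF(\theta,t)|\,dt\le C\sup_t|F(\theta,t)| \tag{3.4}$$

**Finding an ellipsoid.**

Let $\Theta$ be the set in (3.1), and assume $|\Theta|>0$. By (3.4), above each $\theta\in\Theta$ there is a point $z=(\theta,t)$ with $|F(z)|\ge c\gamma$. Put

$$m=\max_{|\omega|<r}\lambda^{-\eta|\omega|}|\partial^\omega F(z)|$$

Then $m\ge c\gamma\ge\lambda^{-r\eta}$. By Taylor's theorem, within distance $\lambda^{-\eta}$ of $z$ we have $\lambda^{-\eta|\omega|}|\partial^\omega F|\le Cm$ for all $|\omega|\le r$.

Consequently, the derivative attaining the maximum keeps its sign, and at least half its size, on $z+2\rho B$. Here $\rho=c\lambda^{-\eta}$ with $c$ small. For a suitable $c_2>0$, this ball therefore lies in one of the sets

$$W_{\omega,\pm}=\{z'\in\lambda X^*\times\mathbf R:\pm\partial^\omega F(z')\ge c_2\gamma\},\qquad|\omega|<r$$

The sets $Z_{\omega,\pm}=\{z':z'+\rho B\subset W_{\omega,\pm}\}$ together contain a segment of length $2\rho$ above each point of $\Theta$. So one of them, say $Z$, satisfies

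$$|Z|\ge c\lambda^{-\eta}|\Theta| \tag{3.5}$$

The sets $\rho^{-1}Z$ belong to a definable family, with $\gamma$ and $\rho$ as additional parameters. They lie in a ball of radius $R=C\lambda^{1+\eta}$. Apply Lemma 2.2 and scale back. We obtain an ellipsoid $z_0+HB$ inside the corresponding $W_{\omega,\pm}$, where $z_0=(\theta_0,t_0)$ and $H$ is a symmetric matrix with

$$\|H\|\le C\lambda^{1/2},\qquad|\det H|\ge c\lambda^{-2N\eta}|Z|^{1/2} \tag{3.6}$$

**Testing against the ellipsoid.**

Let $w\ge0$ be smooth, supported in $B$, and of integral $1$. Then

$$c_2\gamma\le\Big|\int\partial^\omega F(z_0+Hu)\,w(u)\,du\Big| \tag{3.7}$$

Insert (3.3) and integrate first in $u$, with $y$ fixed. Let $h(u)$ be the value of $t-\lambda\Psi(\theta/\lambda,y)$ at $(\theta,t)=z_0+Hu$.

By (3.6), the derivatives of $h$ of order at least two are bounded on $B$. So are all $u$-derivatives of the amplitudes. With $x_0=\theta_0/\lambda$, we have

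$$\nabla h(0)=H\big(-\nabla_x\Psi(x_0,y),\,1\big)$$

Suppose $|\nabla h(0)|\ge\lambda^\eta$. For some unit vector $e$, we then have $\partial_eh\ge\frac12\lambda^\eta$ throughout $B$. Since $j\ge r$,

$$\kappa^{(j)}(h)=\Big(\frac1{\partial_eh}\,\partial_e\Big)^r\kappa^{(j-r)}(h)$$

After $r$ integrations by parts, the $u$ integral is $O(\lambda^{-r\eta})=O(\gamma/\lambda)$. These values of $y$ are thus negligible in (3.7).

For the other values of $y$, the $u$ integral is $O(1)$. Since $|\nabla_x\Phi-\nabla_x\Psi|\le\lambda^{-1}$, for these $y$ the vector $\nabla_x\Phi(x_0,y)$ lies in the convex set

$$T=\{\xi\in\mathbf R^n:|H(-\xi,1)|\le2\lambda^\eta\}$$

The cone with vertex $0$ and base $(-T)\times\{1\}$ has volume $|T|/N$ and lies in $2\lambda^\eta H^{-1}B$. Hence $|T|\le C\lambda^{N\eta}/|\det H|$.

Now (1.4), (3.6) and (3.7) give

$$\gamma\le C|T|^a\le C\big(\lambda^{3N\eta}|Z|^{-1/2}\big)^a$$

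Together with (3.5), this is (3.1). So (1.5) holds. Only $C_0$, the support of $b$, and finitely many derivative bounds entered the constants, which gives the stated uniformity.

**The operator bound.**

Let $T_\lambda$ be the operator in (1.6). The kernel of $T_\lambda T_\lambda^*$ is

$$K(x,x')=\int e^{i\lambda(\Phi(x,y)-\Phi(x',y))}\,b(x,y)\,\overline{b(x',y)}\,dy$$

For fixed $x'$, the phase still satisfies (1.4). So (1.5) gives $\|K(\cdot,x')\|_{2/a}\le C\lambda^{-na/2+\epsilon}$ uniformly in $x'$, and likewise with the variables exchanged.

By Young's inequality for kernels, the same bound holds for the norm of $T_\lambda T_\lambda^*$ from $L^{(4/a)'}$ to $L^{4/a}$. This proves (1.6). ∎

## 4. $L^2$ estimates and the maximal operator

Let $g$ satisfy (1.3) on a ball of radius $5r_0$. Let $\psi$ be smooth and supported in the concentric ball of radius $r_0$. Let $\mu$ be the image of $\psi(y)\,dy$ under $y\mapsto(y,g(y))$, and let $\mu_t$ be its dilate, so that $\hat\mu_t(\xi)=\hat\mu(t\xi)$.

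**Theorem 4.1.** *For each $p\in(\frac d{d-1},2]$ there are $a<\frac4d$ and $\delta>0$, depending only on $p$ and $d$, with the following property. If (1.3) holds with exponent $a$, then for $\lambda\ge1$,*

$$\Big(\int_{\lambda/8\le|\xi|\le8\lambda}|\hat\mu\hat f|^2\,d\xi\Big)^{1/2}\le C\lambda^{-\frac12-\delta}\|f\|_p \tag{4.1}$$

**Proof.** We may assume that $\lambda$ is large. Write $\xi=(\xi',\tau)$. Where $|\tau|\le c\lambda$, the phase defining $\hat\mu$ is nonstationary and $\hat\mu$ decreases rapidly. That part of (4.1) follows from the Hausdorff–Young inequality. Denote the $L^2$ norm over the remaining region by $\mathcal N(f)$.

We first bound $\hat\mu$ on this region. Insert a smooth cutoff to the set where $|\nabla g(y)+\xi'/\tau|\le\lambda^{-1/2+\epsilon}$. By (1.3), this set has measure at most $C\lambda^{-(1/2-\epsilon)na}$. In the complementary part, each integration by parts gains $\lambda^{-2\epsilon}$. After renaming $\epsilon$, we obtain

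$$\mathcal N(f)\le C\lambda^{-\frac{na}2+\epsilon}\|f\|_2 \tag{4.2}$$

Next define $p_1$ by $\frac1{p_1}=1-\frac a4$. Let $S_\tau$ be convolution on $\mathbf R^n$ with $e^{-i\tau g}\psi$. Then $S_\tau^*S_\tau$ is convolution with

$$I_\tau(x)=\int e^{-i\tau(g(y+x)-g(y))}\,\psi(y+x)\,\overline{\psi(y)}\,dy$$

The $x$-gradient of the phase is $\pm\nabla g(y+x)$, so (1.3) implies (1.4). By (1.5) and Young's inequality,

$$\|S_\tau\|_{L^{p_1}\to L^2}\le\|I_\tau\|_{2/a}^{1/2}\le C|\tau|^{-\frac{na}4+\epsilon}$$

Let $\tilde f(\cdot,\tau)$ be the Fourier transform of $f$ in the last variable. Plancherel's theorem and Hölder's inequality give

$$\mathcal N(f)^2\le C\int_{c\lambda\le|\tau|\le8\lambda}\|S_\tau\tilde f(\cdot,\tau)\|_2^2\,d\tau\le C\lambda^{-\frac{na}2+2\epsilon}\,\lambda^{1-\frac a2}\Big(\int\|\tilde f(\cdot,\tau)\|_{p_1}^{p_1'}\,d\tau\Big)^{2/p_1'}$$

By the Minkowski and Hausdorff–Young inequalities, the last factor is at most $C\|f\|_{p_1}^2$. Thus

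$$\mathcal N(f)\le C\lambda^{\frac12-\frac{ad}4+\epsilon}\|f\|_{p_1} \tag{4.3}$$

Interpolate between (4.2) and (4.3). As $a$ increases to $\frac4d$ and $\epsilon\to0$, the exponent in (4.3) tends to $-\frac12$, and the exponent in (4.2) tends to $-\frac{2n}d<-\frac12$. Also $p_1\to\frac d{d-1}<p$, so the weight of (4.2) in the interpolation has a positive limit. Hence (4.1) holds when $a$ is close enough to $\frac4d$. ∎

**The proof of Theorem 1.1a).**

Since $M$ is bounded on $L^\infty$, we may assume $\frac d{d-1}<p\le2$. Take $a$ from Theorem 4.1. Using a partition of unity, rotations and majorization, we reduce to $Mf=\sup_{t>0}|\mu_t*f|$, with $\mu$ as above and $\psi\ge0$.

Let $P_j$ be the usual Littlewood–Paley projections, and put

$$M_{j,k}f=\sup_{2^k\le t\le2^{k+1}}|\mu_t*P_{j-k}f|,\qquad j\ge1$$

For $u_t=\mu_t*P_jf$, we have

$$\sup_{1\le t\le2}|u_t|^2\le|u_1|^2+2\int_1^2|u_t|\,|\partial_tu_t|\,dt$$

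Differentiating in $t$ costs a factor $2^j$ and multiplies $\mu$ by coordinate functions, which only changes $\psi$. So Theorem 4.1 gives $\|M_{j,0}f\|_2\le C2^{-j\delta}\|f\|_p$.

Outside a fixed ball, the kernels involved decrease rapidly in $2^j|x|$. Splitting $f$ over unit cubes and applying Hölder's inequality therefore gives the same bound in $L^p$. By scaling,

$$\|M_{j,k}f\|_p\le C2^{-j\delta}\|f\|_p \tag{4.4}$$

We combine the scales by the standard bootstrap for positive operators, as in [DuR]. Let $M^L$ be the maximal operator with $2^{-L}\le t\le2^{L+1}$, and let $A_L$ be its $L^p$ norm.

Write $M_{HL}$ for the Hardy–Littlewood operator. Let $\tilde P_j$ be slightly wider projections with $P_j\tilde P_j=P_j$. Then

$$M^Lf\le CM_{HL}f+\sum_{j\ge1}\Big(\sum_{|k|\le L}(M_{j,k}\tilde P_{j-k}f)^2\Big)^{1/2} \tag{4.5}$$

In particular, $A_L$ is finite by (4.4).

Consider the map $(f_k)\mapsto(M_{j,k}f_k)$, with $|k|\le L$. On $L^p(\ell^p)$ its norm is at most $C2^{-j\delta}$, by (4.4). On $L^p(\ell^\infty)$ its norm is at most $CA_L$, because

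$$M_{j,k}f_k\le CM^L\big(M_{HL}\sup_k|f_k|\big)$$

After linearizing the suprema and interpolating, its norm on $L^p(\ell^2)$ is at most $C2^{-j\delta p/2}A_L^{1-p/2}$.

The Littlewood–Paley inequality and (4.5) now give $A_L\le C+CA_L^{1-p/2}$. So $A_L$ is bounded independently of $L$, and $M$ is bounded on $L^p$. ∎

**The proof of Theorem 1.1b).**

Write $Q$ near $q_0$ as $q(y)=(y,g(y))$, and let $V$ be a small neighborhood of $y_0$. Since $\nabla g$ is bounded, it suffices to check (1.3) for boxes $T$ of small volume and bounded sides. Let $T$ have center $\xi$ and sides $\epsilon_i$.

Put $X=\{y\in V:\nabla g(y)\in T\}$ and $\delta=|T|^2$. Let $H$ be the box centered at $0$, parallel to $T$, with sides $\delta/\epsilon_i$. Then $|H|=\delta^n/|T|$, and $H$ has diameter at most $C\delta^{1/2}$. For $y\in X$ and $h\in H$,

$$|g(y+h)-g(y)-\xi\cdot h|\le C\delta$$

Let $f$ be the indicator function of $\{(h,s):h\in2H,\ |s-\xi\cdot h|\le2C\delta\}$. Then $Mf\ge c|H|$ at all points $tq(y)$ with $y\in X$ and $1\le t\le2$. By transversality, these points form a set of measure at least $c|X|$.

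Boundedness on $L^p$ therefore gives $|H|^p|X|\le C\delta|H|$, that is,

$$|X|\le C|T|^{2-(2n-1)(p-1)}$$

As $p$ decreases to $1+\frac1n$, the exponent tends to $\frac1n$. Hence $\alpha(q_0)\ge\frac1{d-1}$. ∎

**The proof of Theorem 1.2.**

For a graph, Lemma 2.4 applied to $\nabla g$ gives $\alpha\ge\frac1{m-1}$ everywhere.

For $Q=\{P=1\}$, Euler's identity $q\cdot\nabla P(q)=m$ shows that $Q$ is smooth and transversal. Let $E$ be the set where $\nu\in T$ in a fixed compact part of $Q$, with $T$ symmetric and convex. The set $\{tq:q\in E,\ 1\le t\le2\}$ has volume at least $c\sigma(E)$, and $\nabla P$ maps it into $CT$. Lemma 2.4 applied to $\nabla P$ again gives $\alpha\ge\frac1{m-1}$.

In both cases $\frac1{m-1}\ge\frac4d$, so Theorem 1.1a) applies.

Transversal points are dense in the graph case as well, since the polynomial $g-y\cdot\nabla g$ has a nonzero leading form. So $M$ is unbounded for $p\le\frac d{d-1}$.

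Finally, let $P=\sum x_i^m$. Near $(0,\dots,0,1)$ we have $|\nabla g(y)|\le C|y|^{m-1}$. Testing (1.3) on balls gives $\alpha\le\frac1{m-1}$ at that point. If $m>d$, Theorem 1.1b) rules out the spherical range. ∎

**The proof of Theorem 1.3.**

Let $l=\lceil\log_2d\rceil$ and $k=4l$. Divide the variables $u_1,\dots,u_k$ into four groups of size $l$. For large $d$, we can choose a set $\Gamma$ of $n-k$ nonconstant squarefree monomials such that:

- each monomial involves the variables of only one group;
- each group is used by at most $d/4$ monomials;
- all the $u_i$ are included.

Identifying monomials with their exponents, we have $s(\Gamma\cup\{0\})\le d/4$. Let $Q$ be the graph, near the origin, of

$$g(u,v)=1+\sum_{\beta\in\Gamma}v_\beta u^\beta$$

This graph is transversal. Since $g$ is affine in $v$, its Hessian has rank at most $2k$.

Let $T$ be convex; we may assume that it lies in a fixed ball. Let $T'$ be its projection to the $v$-coordinates, and let $A$ be the largest volume of a fiber of this projection. Convexity gives $A|T'|\le C|T|$.

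Enclose $T'$ in a box of comparable volume. Apply Lemma 2.3 to the constant $1$ and the coordinates of $(u^\beta)_{\beta\in\Gamma}$ relative to the center and axes of that box. For $a<\frac4d$, it shows that the $u$ near $0$ with $\nabla_vg=(u^\beta)\in T'$ have measure at most $C|T'|^a$.

Now fix $u$ and the $v_\beta$ with $|\beta|>1$. As a function of the remaining $k$ variables, $\nabla_ug$ is a translation. Therefore

$$|\{\nabla g\in T\}|\le CA|T'|^a\le C|T|^a$$

So $\alpha\ge\frac4d$, and Theorem 1.1a) applies.

For the second statement, suppose that the Hessian has rank at most $r$ everywhere, with $8^r\le n/2$. Choose a point where $\phi\ne0$ and the rank is locally constant. Near this point, $\nabla g$ is a submersion onto a manifold of dimension at most $r$.

A piece of that manifold of radius $\rho$ has preimage of measure at least $c\rho^r$. By Taylor expansion to order $2r$, the piece lies within $C\rho^{2r+1}$ of an affine subspace of dimension at most $\binom{3r}r\le n/2$. It is thus contained in a convex body of volume at most $C\rho^{(2r+1)n/2}$.

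It follows that $\alpha\le\frac{2r}{(2r+1)n}<\frac1n$ at this point, and Theorem 1.1b) completes the proof. ∎
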